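\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newenvironment{proof}{\noindent{\bf Proof.}}{\qed}
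\numberwithin{equation}{section}

\title{Anderson Localization for Bernoulli Alloys\\ with Sign-Changing Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a Schr\"odinger operator on $\R^d$, $d\ge2$, in which every lattice site is independently either vacant or occupied by a copy of a fixed potential $u$. The potential may change sign. We assume that it has one sign on an isolated part of its support, or that it is radial, supported in the unit cell and of one sign in an outer layer. We show that if the bottom of the spectrum is negative, then near it the spectrum is pure point with exponentially decaying eigenfunctions, and dynamical localization holds. The proof rests on a Wegner estimate which uses neither monotonicity nor regularity of the disorder.
\end{abstract}

\section{Introduction}

A quantum particle in a crystal whose sites are randomly occupied by identical impurities is described by the operator $-\Delta+\sum_j\omega_ju(\cdot-j)$ with independent $\omega_j\in\{0,1\}$. The states of lowest energy live on rare favorable arrangements of the impurities and are expected to be localized. We prove this, in every dimension $d\ge2$ and without a restriction on the size of $u$, for two classes of impurities with both an attractive and a repulsive part.

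The difficulty is the Wegner estimate, i.e.\ the statement that a given energy is unlikely to be very close to an eigenvalue in a large box. The known proofs follow one of two routes.

The first route averages over the coupling constants and needs a regular distribution. It is available for sign-changing $u$, see \cite{K,HK,V} and, for a lattice model with a sign condition at the boundary of $\supp u$, \cite{ETV}. For reflection symmetric sign-changing $u$, the bottom of the spectrum and the Lifshitz tail were analyzed in \cite{KN}.

The second route is due to Bourgain and Kenig \cite{BK} and applies to Bernoulli variables. It was extended to general distributions in \cite{GK} and to the lattice in \cite{DiS,LZ,LLZ}. Here $u\ge0$ is used twice. It turns a lower bound on an eigenfunction into a lower bound on the shift of the eigenvalue, and it makes Sperner's lemma applicable. If $u$ changes sign, the shift may vanish even where the eigenfunction is large. As far as we know, published results which allow both Bernoulli couplings and a change of sign are restricted to one dimension \cite{DSS}.

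Our proof has three ingredients: (i) a lower bound on the wave scattered by a single impurity, which we use repeatedly to slow down the decay of an eigenfunction; (ii) the fact that a slowly decaying wave detects the insertion of a few impurities into an empty region; and (iii) a switching argument which replaces Sperner's lemma. Ingredient (ii) also gives the initial length scale estimate, without any symmetry of $u$. The idea of probing an eigenfunction at its most influential site at successive distances is due to Imbrie \cite{I}. That one of the two values of a Bernoulli variable must keep a solution large is also the mechanism behind the probabilistic unique continuation principles of \cite{DiS,LLZ}.

\section{Model and Statement of Results}

Let $d\ge2$ and let $u\in L^\infty(\R^d)$ be real with compact support. A \emph{configuration} is a set $S\subset\Z^d$ of occupied sites, and we put
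\[
H_S=-\Delta+V_S,\qquad V_S=\sum_{j\in S}u_j,\qquad u_j=u(\cdot-j).
\]
Under $\PP$ the sites belong to $S$ independently with probability $p\in(0,1)$. Let $E_0\le0$ be the infimum of the almost sure spectrum. By $H_S^L$, $L\in\N$, we denote the analogous operator on the torus $\R^d/L\Z^d$, with a random $S\subset\Z^d/L\Z^d$. Since every finite pattern occurs almost surely, we have $H_S\ge E_0$ for \emph{every} $S$, and hence also $H_S^L\ge E_0$.

We assume that $u$ satisfies one of the following two conditions.

\begin{itemize}
\item[\bf (A)] There are a bounded open set $O$, whose boundary lies in the unbounded component of $\R^d\setminus\supp u$, and a sign $\sigma$, such that $\sigma u\ge0$ on $O$ and $\sigma u\ge c>0$ on some ball in $O$.
\item[\bf (B)] $u(x)=\tilde u(|x|)$, and there are $0<a_1<a_2<\frac12$ such that $\tilde u=0$ on $(a_2,\infty)$, while on $(a_1,a_2)$ the function $\tilde u$ has one sign and is not almost everywhere zero.
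\end{itemize}

\noindent Nothing is required of $u$ outside $O$ in (A), or of $\tilde u$ on $(0,a_1)$ in (B). We also assume that the impurities can bind.

\begin{itemize}
\item[\bf (N)] $E_0=-\mu^2<0$.
\end{itemize}

\begin{theorem}\label{thm:loc}
Assume {\bf (N)} and either {\bf (A)} or {\bf (B)}. For every $s>0$ there is a $\delta>0$ such that, almost surely, $H_S$ has pure point spectrum in $I=[E_0,E_0+\delta]$ with exponentially decaying eigenfunctions. Moreover, for every compact set $Y$,
\be\label{dyn}
{\mathbb E}\,\sup_t\big\|\,|x|^se^{-itH_S}{\bf 1}_I(H_S){\bf 1}_Y\big\|<\infty .
\ee
\end{theorem}

The main step is the following Wegner estimate.

\begin{theorem}\label{thm:wegner}
Under the same assumptions, for every $\xi>0$ there are $\delta>0$ and $L_0$ such that for $|E-E_0|\le\delta$ and $L\ge L_0$
\[
\PP\big\{\dist(E,\sigma(H_S^L))\le\exp(-L^{1/4})\big\}\le L^{-\xi}.
\]
\end{theorem}

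\begin{remark}
Condition {\bf (A)} covers every nonzero finite linear combination of continuous nonnegative bumps supported in disjoint closed balls, for example a dipole. Any $u$ satisfies it after an arbitrarily small bump has been added outside a ball containing its support. Condition {\bf (B)} covers a repulsive core with an attractive shell, and any nonzero radial profile in the cell with finitely many sign changes. Condition {\bf (N)} holds whenever $\int u\le0$, as one sees from a sparse periodic configuration. It also holds for $gu$ with large $g$ if $u$ has a nontrivial negative part.
\end{remark}

\begin{remark}
We do not treat arbitrary $u$. Conditions {\bf (A)} and {\bf (B)} are used only in Lemma~\ref{lem:scat}, which excludes waves that pass the impurities without being scattered. The case $E_0=0$ is not treated either.
\end{remark}

We write $B(x,r)$ for open balls, $B(r)=B(0,r)$, and $\Lambda_l(x)$ for the open cube of side $l$ centered at $x\in\Z^d$. The norms of $L^2(Y)$ and $L^\infty(Y)$ are $\|\cdot\|_Y$ and $|\cdot|_Y$. A \emph{solution for $S$} is a real function with $(H_S-E)\psi=0$. Constants $C,c,\gamma>0$ may depend on $d,u,p$ and change from line to line. Interior elliptic estimates and Harnack's inequality are used freely, and so is the Combes--Thomas estimate \cite[Theorem 2.4.1]{S}, by which the resolvent at distance $\eta\le1$ below the spectrum decays at a rate of at least $c\eta$.

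The rest of the paper is arranged as follows. Section~\ref{sec:scat} bounds the scattered wave from below. In Section~\ref{sec:dilute} we show that waves in an empty region detect impurities. Section~\ref{sec:bottom} contains the initial estimates, and the two theorems are proved in Section~\ref{sec:loc}. The unique continuation estimates are collected in the appendix.

\section{Lower bound on the scattered wave}\label{sec:scat}

Fix $r_0\ge\sqrt d$ with $\supp u\subset B(r_0-1)$, and let $A=\{r_0<|x|<2r_0\}$. In this section $E$ is sufficiently close to $E_0$ and $S$ is arbitrary. We compare a solution $\psi$ for $S$ with solutions $\psi^{(j)}$ for $S\triangle\{j\}$, where $j\in\{0,e_1\}$.

\begin{theorem}\label{thm:far}
Let $n\ge1$ and $\rho=|y|\ge C$. Suppose the three solutions are defined on $B(4\rho)$ and
\[
|\psi|_{B(3r_0)}+\max_j|\psi^{(j)}-\psi|_{B(4\rho)}\le e^n|\psi|_{B(r_0)} .
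\]
Then one of them, $\psi'$, satisfies
\[
|\psi'|_{B(y,1)}\ge\exp\big(-(n+\rho^2)(\log\rho)^C\big)\,|\psi|_{B(r_0)} .
\]
\end{theorem}

Note that $n$ is multiplied only by a power of $\log\rho$, whereas $\psi$ itself may decay like $e^{-cn\rho}$.

\medskip
\begin{proof}
Normalize $e^n|\psi|_{B(r_0)}=1$. By Lemma~\ref{lem:scat} below, one of the differences $\varphi=\psi^{(j)}-\psi$ satisfies $|\varphi|_A\ge e^{-Cn}$. It is a solution for $S$ outside $\supp u_j$. Let $m(t)$ be its $L^2$ norm on $\{t<|x|<2t\}$. Then $m(4r_0)\ge e^{-Cn}$ by \eqref{PS}.

Apply the Carleman estimate \eqref{carl} to $\varphi$ times a cutoff which equals one on $\{2r_0\le|x|\le\rho\}$ and has compact support in $\{r_0<|x|<2\rho\}$. For $\tau\ge C\rho^2$ the potential is absorbed, and we get
\[
(4r_0)^\tau m(4r_0)\le C(2r_0)^{\tau}+C(2\rho)^{\tau+2}m(\rho).
\]
Taking $\tau$ of size $C(n+\rho^2)$ gives $m(\rho)\ge\exp(-C(n+\rho^2)\log\rho)$. A bound of the same form then holds on some unit ball centered in $\{\rho\le|x|\le2\rho\}$. Join its center to $y$ within this shell by a bounded number of steps of length at most $\rho/50$. At each step Theorem~\ref{thm:BK} multiplies the exponent by at most $C\log\rho$. This proves the lower bound for $\varphi$, and hence for $\psi$ or $\psi^{(j)}$.
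\end{proof}

\begin{lemma}\label{lem:scat}
If the three solutions are defined and bounded by one on $B(3r_0)$, then
\[
|\psi|_{B(r_0)}\le C\e^\gamma,\qquad \e:=\max_j|\psi^{(j)}-\psi|_A .
\]
\end{lemma}

\begin{proof}
By \eqref{PS} it suffices to show that $\psi=O(\e^\gamma)$ on some fixed ball.

\emph{Case} (A). We use a quantitative form of the energy argument which excludes low transmission eigenvalues, cf.\ \cite{CPS}. We may assume $O\subset B(r_0)$. Label $\psi$ and $\psi^{(0)}$ as $\psi_0,\psi_1$ so that on $O$ they belong to operators $H$ and $H+W$ with $W=|u|{\bf 1}_O$. Then $\varphi=\psi_1-\psi_0$ solves $(H-E)\varphi=-W\psi_1$ on $O$. By \eqref{PS}, applied in the unbounded component of $\R^d\setminus\supp u$, we have $\varphi=O(\e^\gamma)$ in a neighborhood of $\partial O$ disjoint from $\supp u$. Let $\eta\in C_0^\infty(O)$ equal one on the rest of $O$. Then
\begin{align*}
\int W\psi_1\psi_0&=-\langle[H,\eta]\psi_0,\varphi\rangle=O(\e^\gamma),\\
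\int W\psi_1\varphi&=-\langle\eta\varphi,(H-E)\eta\varphi\rangle+\|\varphi\nabla\eta\|^2 .
\end{align*}
Adding these gives $\int W\psi_1^2+\langle\eta\varphi,(H-E)\eta\varphi\rangle=O(\e^\gamma)$. Only finitely many potentials occur on $B(r_0)$. By strict domain monotonicity, each has Dirichlet ground state energy greater than $E_0$. So the second term is at least $c\|\eta\varphi\|^2$. Hence $\int W\psi_i^2=O(\e^\gamma)$ for $i=0,1$, and $W\ge c$ on a ball.

\emph{Case} (B). All three functions solve the free equation in the connected set $D=B(3r_0)\setminus\bigcup_{j\in\Z^d}\overline{B(j,a_2)}$. Among $\psi,\psi^{(0)}$ let $\psi_0$ be the one for which the origin is vacant and $\psi_1$ the other. Then $\varphi=\psi_1-\psi_0$ is $O(\e^\gamma)$ on compact subsets of $D$, and $(-\Delta+u-E)\varphi=-u\psi_0$ on $B(\frac12)$.

For a normalized spherical harmonic $Y$ of degree $k$, let $r^kf_k(r)Y$ and $r^kg_k(r)Y$ be the regular solutions without and with $u$, where $f_k(0)=g_k(0)=1$. The radial Volterra equation shows that $f_k\ge1$ and that $f_k,g_k\to1$ in $C^1[0,1]$ as $k\to\infty$. Write $\psi_0=\sum_Yc_Yr^kf_kY$, so that $|c_Y|\le C2^k$. We test the equation for $\varphi$ with $r^kg_kY$ times a radial cutoff and find, uniformly in $Y$,
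\[
c_Y\int_0^{a_2}\tilde u\,f_kg_k\,r^{2k+d-1}\,dr=O(\e^\gamma).
\]
For $k$ greater than some $k_1$ the outer layer dominates, and the integral has modulus at least $a_1^{2k}$. Interpolating between the two bounds on $c_Y$, we see that the terms with $k>k_1$ sum to $O(\e^\gamma)$ on $B(a_3)$, where $a_2<a_3<\frac12$. Hence on $\{a_2+c<|x|<a_3\}$
\[
\psi=P_0+O(\e^\gamma),\qquad P_0(x)=\int_{|\theta|=1}e^{\sqrt{-E}\,\theta\cdot x}q_0(\theta)\,d\theta,
\]
with a bounded spherical polynomial $q_0$ of degree at most $k_1$. In the same way $\psi=P_1(\cdot-e_1)+O(\e^\gamma)$ on the corresponding shell around $e_1$, with a polynomial $q_1$. By \eqref{PS} for $\psi-P_0$ in $D$, we get $P_0-P_1(\cdot-e_1)=O(\e^\gamma)$ on that shell.

This difference vanishes only if $q_0=e^{-\sqrt{-E}\,\theta_1}q_1$. Restricting to great circles through $e_1$, we see that then $q_0=q_1=0$, because $\exp(-\sqrt{-E}\cos t)$ is not a quotient of trigonometric polynomials. The space of pairs $(q_0,q_1)$ has finite dimension, so $q_0=O(\e^\gamma)$, uniformly for $E$ near $E_0$. Thus $\psi=O(\e^\gamma)$ on the first shell.
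\end{proof}

\section{Dilute configurations}\label{sec:dilute}

Until Proposition~\ref{prop:ball} we take $E=E_0$. We write $G_S=(H_S-E_0)^{-1}$ when this exists, and $G=G_\emptyset$. The convolution kernel of $G$ is asymptotic to $g(x)=c|x|^{-(d-1)/2}e^{-\mu|x|}$. Thus for bounded $f$ of compact support
\be\label{far}
\langle f(\cdot-k),Gf\rangle=g(k)\big(a_f(\theta)a_f(-\theta)+o(1)\big),\qquad a_f(\theta)=\int e^{\mu\theta\cdot x}f(x)\,dx,
\ee
as $k\to\infty$, where $\theta=k/|k|$. If $a_f\equiv0$, the expansion of the kernel in spherical harmonics shows that $Gf$ has compact support. Otherwise $a_f(\theta)a_f(-\theta)\ne0$ on a dense open set, since $a_f$ is analytic and the sphere is connected.

\begin{lemma}\label{lem:gap}
There is a $K_1\ge10r_0$ such that $H_S\ge E_0+c$ whenever the points of $S$ are at mutual distance at least $K_1$. We call such sets \emph{dilute}.
\end{lemma}

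\begin{proof}
By the IMS formula it suffices to consider $S=\{0\}$. If the claim fails for this $S$, there is a ground state $\chi>0$ with energy $E_0$. Then $\chi=Gf$ with $f=-u\chi$, so $a_f\not\equiv0$. The quadratic form of $H_{\{0,k\}}-E_0$ at $\chi\pm\chi(\cdot-k)$ equals $\mp2\langle f(\cdot-k),Gf\rangle+O(g(k)^2)$. By \eqref{far} this is negative for a suitable $k$ and sign, which is impossible.
\end{proof}

Let $S,S'$ be dilute and differ at finitely many sites, and put $W=V_{S'}-V_S$. Let $\psi$ be a solution for $S$ on an open set containing $\supp W$. We define a solution for $S'$ and the associated \emph{energy shift} by
\[
\psi^{S'}=\psi-G_{S'}W\psi,\qquad \cF_{S\to S'}(\psi)=\langle\psi,W\psi^{S'}\rangle .
\]
The resolvent identity gives $(\psi^{S'})^{S''}=\psi^{S''}$ and
\be\label{cocycle}
\cF_{S\to S''}(\psi)=\cF_{S\to S'}(\psi)+\cF_{S'\to S''}(\psi^{S'}).
\ee
We call $\psi$ \emph{invisible} if $\cF_{S\to S'}(\psi)=0$ for all such $S'\supset S$. In that case $\psi^{S'}$ is invisible as well. Invisibility is preserved by lattice translations. It is also preserved by local limits of $(S,\psi)$, since the resolvents then converge strongly.

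\begin{lemma}\label{lem:exp}
For $\kappa\in\R^d$ with $|\kappa|=\mu$, the solution $h(x)=e^{\kappa\cdot x}$ for $S=\emptyset$ is not invisible.
\end{lemma}

\begin{proof}
Let $f=uh^{\{0\}}$, so that $h^{\{0\}}=h-Gf$. If $a_f\equiv0$, then $h^{\{0\}}=h$ on $A$ by unique continuation. By translation the same holds for $h^{\{e_1\}}$, contradicting Lemma~\ref{lem:scat}. So $a_f\not\equiv0$.

Put $T_k=u_k-u_kG_{\{k\}}u_k$. Then $T_kh=h(k)f(\cdot-k)$ and $G_{\{k\}}u_k=GT_k$. By the resolvent identity, $u_k-u_kG_{\{0,k\}}u_k=T_k+O(g(k)^2)$ in norm. Hence
\[
\cF_{\{0\}\to\{0,k\}}(h^{\{0\}})=h(k)^2\cF_{\emptyset\to\{0\}}(h)-2h(k)\langle f(\cdot-k),Gf\rangle+O\big(g(k)^2(1+h(k)^2)\big).
\]
If $h$ is invisible, both shifts vanish. We divide by $g(k)h(k)$ and use $g(k)h(k)^{\pm1}\to0$. Then \eqref{far} gives $a_f(\theta)a_f(-\theta)\equiv0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:half}
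Let $S$ be dilute, with $V_S=0$ on a half space $D=\{x\cdot\theta>t_0\}$, $|\theta|=1$. Then no bounded solution $\psi\not\equiv0$ on $D$ is invisible.
\end{lemma}

\begin{proof}
Suppose $\psi$ is invisible. By Lemma~\ref{lem:scat} and unique continuation, there is a site $j$ deep inside $D$ such that $\varphi=\psi^{S\cup\{j\}}-\psi$ does not vanish identically on $\{x\cdot\theta\ge t_1\}$, where $t_1=j\cdot\theta+r_0$. For a bounded free solution $f$ on this half space, the function
\[
m_f(t)=e^{\mu t}\sup_{x\cdot\theta=t}|f(x)|
\]
is nonincreasing by the maximum principle.

We claim that $m_\varphi$ does not decay exponentially. By the Combes--Thomas estimate $\varphi$ decays exponentially in $|x|$. So its Fourier transform along the hyperplanes $x\cdot\theta=t$ is analytic, and
\[
\hat\varphi(k,t)=\hat\varphi(k,t_1)\,e^{-(t-t_1)\sqrt{\mu^2+|k|^2}} .
\]
There are arbitrarily small $k$ with $\hat\varphi(k,t_1)\ne0$. Up to an error $O(e^{-2\mu t})$, the Fourier integral may be restricted to $|x|\le Ct$. The claim follows.

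Thus for one of the invisible solutions $f\in\{\psi,\psi^{S\cup\{j\}}\}$ the function $m_f$ does not decay exponentially. Hence there are $t_n\ge t_1+2n$ with $m_f(t_n-n)<(1+\frac1n)m_f(t_n)$, for $n\ge2$. Choose $x_n$ with $x_n\cdot\theta=t_n$ at which the supremum is attained up to a factor $1-\frac1n$. Divide $f$ by $f(x_n)$ and move the origin to a lattice point nearest to $x_n$. A subsequence converges to an invisible solution $h$ for $S=\emptyset$ on $\R^d$, and $e^{\mu\theta\cdot x}h$ attains a positive maximum. This function is annihilated by $\Delta-2\mu\theta\cdot\nabla$, so it is constant. This contradicts Lemma~\ref{lem:exp}.
\end{proof}

We will use this in the following finite volume form, in which the wave may vary extremely fast.

\begin{proposition}\label{prop:ball}
For every sufficiently large $K$ there is a $c_K>0$ with the following property. Let $|E-E_0|\le c_K$. For each dilute $T\subset B(K/2)$ let $\psi_T$ be a solution for $T$ on $B(K)$. Assume that for all $T,T'$
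\be\label{ballhyp}
|\psi_{T'}-\psi_T|_{B(K)}\le e^{\sqrt K}|\psi_T|_{\supp(V_{T'}-V_T)},\qquad |\psi_\emptyset|_{B(K)}\le e^{K^{21}}|\psi_\emptyset|_{B(1)} .
\ee
Then $|\langle\psi_T,(V_{T'}-V_T)\psi_{T'}\rangle|\ge c_K|\psi_\emptyset|^2_{B(1)}$ for some $T,T'$.
\end{proposition}

\begin{proof}
If this fails for some $K$, then by compactness there is a family satisfying \eqref{ballhyp} with $E=E_0$ and $|\psi_\emptyset|_{B(1)}=1$, for which all the pairings vanish. Suppose this happens for arbitrarily large $K$. We cut off $\psi_{T'}-\psi_T$ outside $B(3K/4)$ and apply the Combes--Thomas estimate to $G_{T'}$. This gives
\be\label{approx}
\psi_{T'}=(\psi_T)^{T'}+O(e^{-cK})\,|\psi_T|_{\supp(V_{T'}-V_T)}\qquad\text{on }B(2K/3).
\ee

\step{1} \emph{Reduction to a bounded growth rate.} Let $M_T(t)=|\psi_T|_{B(t)}$ and let $K_2\ge10K_1$ be a large constant. We say that $(T,t)$ has growth $n$ if
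\[
T\cap B(t+2K_1)=\emptyset,\qquad 0<M_T(t)\le e^nM_T(t-K_2).
\]
Thus $(\emptyset,K/3)$ has growth $K^{21}$.

Suppose $(T,t)$ has growth $n$, with $K/4\le t\le K/3$. There is a $t'\in[t-K_2,t-4r_0]$ with $M_T(t'+4r_0)\le e^{Cn/K_2}M_T(t')$. By the maximum principle, $M_T(t')$ is attained at some $x$ with $|x|=t'$. Let $j$ be a lattice point nearest to $x$. Adding $j$ or $j+e_1$ keeps $T$ dilute, and by \eqref{approx} it changes $\psi_T$ by at most $CM_T(t'+4r_0)$. We apply Theorem~\ref{thm:far}, centered at $j$, with $y=(1-3K_2/t')x$. It gives a set $T'\in\{T,T\cup\{j\},T\cup\{j+e_1\}\}$ such that $(T',t'-3K_1)$ has growth
\[
C(n/K_2+K_2^2)(\log K_2)^C\le n/2+K_2^3 ,
\]
once $K_2$ is large enough. After $O(\log K)$ steps we reach a pair $(T,t)$ with $t\ge K/4$ and growth at most $3K_2^3$.

\step{2} \emph{Passage to the limit.} Let $x$ be a point where $M_T(t-K_2)$ is attained. Divide $\psi_T$ by $\psi_T(x)$, move the origin to a nearest lattice point, and let $K\to\infty$. Along a subsequence, $B(t)$ converges to a half space, $T$ to a dilute set whose potential vanishes there, and $\psi_T$ to a bounded nonzero solution. The limit is invisible by \eqref{approx}, which contradicts Lemma~\ref{lem:half}.
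\end{proof}

\section{The Bottom of the Spectrum}\label{sec:bottom}

We do not know which configurations minimize the ground state energy. Instead we find one finite pattern which can always be improved. We then use it to estimate the probability of nonresonant cubes.

\subsection{Deterministic Part}

For a solution $h$ for $S$, a finite modification $S'$ of $S$ and $\varphi\in C_0^\infty$, we put
\[
Q(S',\varphi)=\langle h,Wh\rangle+2\langle\varphi,Wh\rangle+\langle\varphi,(H_{S'}-E)\varphi\rangle,\qquad W=V_{S'}-V_S .
\]
This is the change of the quadratic form of $H_S-E$ when $(S,h)$ is replaced by $(S',h+\varphi)$. For dilute $S,S'$ and $E=E_0$, its infimum over $\varphi$ is $\cF_{S\to S'}(h)$.

\begin{lemma}\label{lem:pattern}
There are $\rho_*\ge r_0$ and $S_*\subset B(\rho_*)$ with the following property. Let $S\cap B(2\rho_*)=S_*$, let $|E-E_0|\le c$, and let $h>0$ be a solution for $S$ on $B(2\rho_*)$. Then there are $S'$ with $S\triangle S'\subset B(\rho_*)$ and $\varphi\in C_0^\infty(B(\rho_*))$ such that $\|\varphi\|\le Ch(0)$ and $Q(S',\varphi)\le-c\,h(0)^2$.
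\end{lemma}

\begin{proof}
By Harnack's inequality and compactness, it suffices to find a finite dilute $S_*$ such that every positive solution for $S_*$ on $\R^d$, at $E=E_0$, has a negative energy shift. Such a solution $\tilde h$ equals $h^{S_*}$, where $h=\tilde h+GV_{S_*}\tilde h$ is a free solution. By the maximum principle $h>0$. Therefore \cite{CL}
\[
h(x)=\int_{|\kappa|=\mu}e^{\kappa\cdot x}\,d\nu(\kappa)
\]
with a positive measure $\nu$. In particular $|\nabla\log h|\le\mu$.

\step{1} \emph{Distant clusters decouple.} Let $S=\bigcup_iS_i$ with $S_i=T_i+x_i$, where the $T_i$ are finitely many fixed finite dilute sets, and let the mutual distances of the $x_i$ tend to infinity. We have
\[
h^S=h^{S_i}-\sum_{k\ne i}G_{S_i}V_{S_k}h^S,\qquad g(x_i-x_k)h(x_k)=o(h(x_i)).
\]
It follows first that $\max_i\|V_{S_i}h^S\|/h(x_i)$ is bounded, and then that $h^S=h^{S_i}+o(h(x_i))$ at bounded distance from $x_i$. So the other clusters change the energy shift of a fixed modification near $x_i$ by $o(h(x_i)^2)$, uniformly in $h$.

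\step{2} \emph{Measures of small variance.} By Lemma~\ref{lem:exp} and compactness of the sphere, there are $T_1,\dots,T_m$ with $\max_i|\cF_{\emptyset\to T_i}(e^{\kappa\cdot x})|\ge c$ for all $\kappa$. Place these sets and $T_0=\emptyset$ far apart, and call their union $T_*$. If the shift of $T_i$ is at most $-c$, we insert $T_i$ at the empty place. If it is at least $c$, we remove $T_i$ from its own place, which has the opposite shift by \eqref{cocycle}. By Step 1, one of finitely many modifications of $T_*$ has a uniformly negative shift for $(e^{\kappa\cdot x})^{T_*}$. By continuity the same is true for $h^{T_*}$ if $\nu$ is a probability measure whose variance is below some $c>0$.

\step{3} \emph{General measures.} Seen from a point $x$, the solution $h$ corresponds to the probability measure $\nu_x=e^{\kappa\cdot x}\nu/h(x)$. The variance of $\kappa_i$ under $\nu_x$ is $\partial_i^2\log h(x)$. It changes by a bounded factor when $x$ moves by a unit distance, and its integral along any line parallel to $e_i$ is at most $2\mu$. So on the grid $\{n,2n,\dots,Mn\}^d$ the average variance of $\nu_x$ is at most $C/M$, for all $n$ and $h$. Take $M$ large, then $n$ large, and let $S_*$ be the union of the sets $T_*+x$ over this grid. Steps 1 and 2 complete the proof.
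\end{proof}

We say that $S$ has a \emph{copy} of the pattern at $x\in\Z^d$ if $(S-x)\cap B(2\rho_*)=S_*$.

\begin{lemma}\label{lem:lift}
Let $S$ be a configuration on the torus of side $L$. Let $B$ be a ball, possibly empty, on which $V_S$ is the potential of a dilute configuration on the torus. If every point outside $B$ is within distance $w\ge1$ of a copy, then $H_S^L\ge E_0+e^{-Cw}$.
\end{lemma}

\begin{proof}
Let $h>0$ be the normalized ground state and $E$ its energy. We may assume that $E$ is close to $E_0$. Choose a maximal set of copies at mutual distance at least $5\rho_*$, and apply Lemma~\ref{lem:pattern} at all of them simultaneously. We obtain $S'$ and $h'$ with $\|h'\|\le C$ and
\[
0\le\langle h',(H^L_{S'}-E_0)h'\rangle\le-c\sum_xh(x)^2+C(E-E_0),
\]
where $x$ runs over the chosen copies. By Harnack's inequality $\|h\|^2_{B^c}\le e^{Cw}(E-E_0)$. On the other hand, Lemma~\ref{lem:gap} gives $E-E_0\ge c-C\|h\|_{B^c}^2$.
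\end{proof}

\begin{definition}
The cube $\Lambda_l(x)$ is {\bf good} for $S$, at energy $E$, if for all $\psi\in H^2(\Lambda_l(x))$
\[
\|\psi\|_{\Lambda_{l/2}(x)}\le e^{-\sqrt l}\,\|\psi\|_{\Lambda_l(x)}+e^{l^{1/4}}\|(H_S-E)\psi\|_{\Lambda_l(x)} .
\]
\end{definition}

\begin{corollary}\label{cor:good}
Let $l\ge C$, $|E-E_0|\le l^{-1/4}$ and $w_l=(\log l)^{2/3}$. Let $B$ be empty or a ball $B(x,K)$ with $K\le l$, on which $V_S$ is the potential of a dilute set. If every point of $\Lambda_{3l}(x)\setminus B$ is within distance $w_l$ of a copy, then $\Lambda_l(x)$ is good.
\end{corollary}

\begin{proof}
Embed $\Lambda_{3l}(x)$ in a torus of side $\lceil5l\rceil$, and fill the rest of the torus with copies. By Lemma~\ref{lem:lift} the resulting operator is at least $E_0+2l^{-1/4}$. Apply its resolvent to $(H_S-E)(\chi\psi)$, where $\chi\in C_0^\infty(\Lambda_{l}(x))$ equals one on $\Lambda_{3l/4}(x)$. By the Combes--Thomas estimate, the commutator term carries a factor $\exp(-cl^{3/4})$ on $\Lambda_{l/2}(x)$.
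\end{proof}

\subsection{Probabilistic Part}

We now fix the parameters, in the following order. Choose an integer $\alpha\ge1000$ with
\be\label{alpha}
50d\,(4\log\alpha+2)\le\alpha/100,
\ee
and let $\xi\ge4d\alpha$. Next choose $K$ large, then $l_0$ large, and finally $\delta$ small. We fix $E$ with $|E-E_0|\le\delta$ and consider the hypothesis

\medskip\noindent
$G(l)$:\quad $\PP\{\Lambda_l(0)\text{ is not good}\}\le l^{-\xi}$.

\medskip\noindent
For large $w$, a ball of radius $w/4$ contains at least $w$ disjoint copies, except with probability $\exp(-cw^d)$. As $d\ge2$, for $w=w_l$ this is smaller than any power of $l$. By Corollary~\ref{cor:good},
\be\label{initial}
G(l)\ \text{ holds for }\ l_0\le l\le l_0^\alpha .
\ee

Next we describe the modifications that we will use at scale $l\ge l_0$. Let $\rho_0=2K$ and $\rho_{k+1}=\rho_k^{50/49}$, and let $k_*$ be the first index with $\rho_{k_*}\ge l^{1/3}$. Then $\rho_{k_*}\le l^{0.35}$, and $\rho_{k+1}\ge100\rho_k$ for all $k$. A set $T$ is \emph{admissible at} $z\in\Z^d$ if it consists of a dilute subset of $B(z,K/2)$ and of at most one site from each shell $\rho_k\le|j-z|\le50\rho_k$, $0\le k\le k_*$.

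We have $\prod_{i\le k}(101\rho_i)^d\le\rho_k^{100d}$ and $|T|\le C_K+C\log\log l$. Hence there are at most $l^{40d}$ admissible sets at $z$, and the map $S\mapsto S\triangle T$ changes probabilities by at most a factor $l$. Similarly, at most $C_K\rho^{100d}$ different parts of admissible sets influence $\Lambda_\rho(z)$, and each changes probabilities by at most a factor $C_K\rho$.

\begin{definition}
A site $z$ is {\bf nice} if $S\cap B(z,K+r_0)=\emptyset$ and the cubes $\Lambda_\rho(z)$, with $\rho\in[K,l^{3/4}]$ a power of two, are good for $S\triangle T$ for all $T$ admissible at $z$. The cube $\Lambda_l(x)$ is {\bf robust} if $\Lambda_{l/2}(x)$ contains a nice site and $\Lambda_l(x)$ is good for $S\triangle T$ whenever $T$ is admissible at some site.
\end{definition}

\begin{lemma}\label{lem:robust}
If $G(\rho)$ holds for $l_0\le\rho\le l$, then $\PP\{\Lambda_l(x)\text{ is not robust}\}\le l^{-\xi/2}$.
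\end{lemma}

\begin{proof}
Condition on $S\cap B(z,K+r_0)=\emptyset$. For large $K$, the following event has conditional probability at least $\frac34$: for each power of two $\rho\ge K$, every point of $\Lambda_{3\rho}(z)\setminus B(z,K)$ has $w_\rho$ disjoint copies within distance $w_\rho$, all lying outside $B(z,K+r_0)$. The outer sites of an admissible set have distances from $z$ which differ by at least $K$, so they cannot destroy all these copies. By Corollary~\ref{cor:good}, the requirement in the definition of a nice site then holds for $\rho\le l_0$.

It fails for some $\rho>l_0$ with conditional probability at most $\sum_{\rho>l_0}C_K\rho^{100d+1-\xi}\le\frac14$. So $z$ is nice with a probability bounded below in terms of $K$. This event depends only on the sites within distance $Cl^{3/4}$ of $z$. Hence $\Lambda_{l/2}(x)$ contains a nice site, except with a probability smaller than any power of $l$. By a union bound, the second requirement for robustness fails with probability at most $l^{50d-\xi}$.
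\end{proof}

\section{Localization}\label{sec:loc}

We prove Theorem~\ref{thm:wegner} together with $G(l)$ by induction on the scale. Let $L\in\N$, $l=L^{1/\alpha}\ge l_0$, and assume $G(\rho)$ for $l_0\le\rho\le l$. We abbreviate
\[
\Gamma=e^{l^{1/4}},\qquad \e=e^{-\sqrt l}.
\]

\subsection{The energy shift at a nice site}

\begin{lemma}\label{lem:nice}
Let $z$ be nice. For each $T$ admissible at $z$ let $\psi_T$ be a solution for $S\triangle T$ on $\Lambda_l(z)$, and put $W_{TT'}=V_{S\triangle T'}-V_{S\triangle T}$. Assume that for all $T,T'$
\[
\|\psi_{T'}-\psi_T\|_{\Lambda_l(z)}\le\Gamma^5\|W_{TT'}\psi_T\|,\qquad |\psi_\emptyset|_{B(z,\sqrt l)}\le e^{l^6}|\psi_\emptyset|_{B(z,1)} .
\]
Then $|\langle\psi_T,W_{TT'}\psi_{T'}\rangle|\ge e^{-l^7}|\psi_\emptyset|^2_{B(z,1)}$ for some $T,T'$.
\end{lemma}

\begin{proof}
Let $z=0$. The difference $\varphi=\psi_{T'}-\psi_T$ solves $(H_{S\triangle T'}-E)\varphi=-W_{TT'}\psi_T$. Using the good cubes $\Lambda_\rho(0)$ in decreasing order, we get $\|\varphi\|_{\Lambda_{\rho/2}(0)}\le2e^{\rho^{1/4}}\|W_{TT'}\psi_T\|$. Consequently
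\be\label{local}
|\psi_{T'}-\psi_T|_{B(\rho)}\le e^{\sqrt\rho}\,|\psi_T|_{\supp W_{TT'}}\qquad\text{if }K\le\rho\le\sqrt l,\ \ \supp W_{TT'}\subset B(\rho).
\ee

Put $M_T(t)=|\psi_T|_{B(t)}$. Let $\rho=\rho_k$. Suppose $T$ meets only shells of index greater than $k$, and
\be\label{casc}
M_T(50\rho)\le e^{\rho^{20}}M_T(1).
\ee
This holds for $k=k_*$ and $T=\emptyset$. We claim that by adding at most one site of the $k$-th shell we obtain a set $T'$ with
\be\label{casc2}
M_{T'}(1)\ge e^{-\rho^{19.5}}\max\{M_{T'}(\rho),M_T(1)\}.
\ee
Choose $t\in[30\rho,40\rho]$ with $M_T(t+4r_0)\le e^{C\rho^{19}}M_T(t)$, and let $M_T(t)$ be attained at $x$. If $|x|\le2\rho$, then Theorem~\ref{thm:BK} gives \eqref{casc2} with $T'=T$. Otherwise we apply Theorem~\ref{thm:far}, centered at a lattice point nearest to $x$, with the origin as the target. By \eqref{local} we may take $n=C\rho^{19}$, and also $M_{T'}(\rho)\le e^nM_T(t)$. This proves \eqref{casc2}.

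Since $\rho_k^{19.5}\le\rho_{k-1}^{20}$, \eqref{casc2} implies \eqref{casc} for $T'$ and $k-1$. We continue down to $k=0$ and then keep the sites in the shells fixed. By \eqref{local} and \eqref{casc2}, Proposition~\ref{prop:ball} applies to the family indexed by the dilute subsets of $B(K/2)$. In the process $M(1)$ has decreased by at most a factor $\exp(2\rho_{k_*}^{19.5})\le\exp(l^{6.9})$, and the lemma follows.
\end{proof}

\subsection{Reduction to a finite matrix}

We now work on the torus, write $H=H^L_S$, and measure distances in the maximum norm. Let $m=8\alpha$. Cubes of side $l$ whose centers are more than $3l$ apart are independent. So by Lemma~\ref{lem:robust}, except with probability
\be\label{fewbad}
(L^dl^{-\xi/2})^m\le L^{-2\xi},
\ee
there are sites $x_1,\dots,x_m$ such that all cubes $\Lambda_l(x)$ centered more than $3l$ away from them are robust. We regard these sites as fixed and sum over them at the end.

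There are $R\in[L^{1/10},100^mL^{1/10}]$ and a subset $\{y_i\}$ of the $x_i$, with mutual distances at least $10R$, such that every $x_i$ is within $R/4$ of this subset. Indeed, start from $R=L^{1/10}$, and whenever two points are too close, discard one and multiply $R$ by $100$. We put
\[
r(x)=\min_i|x-y_i|_\infty,\qquad \Omega_r=\{x:r(x)>r\}.
\]
Let $\mathcal C$ be the union of the unit cells within distance $5l$ of the $x_i$. Let $Y$ be a set outside $\mathcal C$ and $Y^+$ its $l$-neighborhood. Summing over good cubes with bounded overlap gives
\be\label{sumgood}
\|\psi\|_Y\le C\e\|\psi\|_{Y^+}+C\Gamma\|(H-E)\psi\|_{Y^+}.
\ee
Subdivide $\mathcal C$ into cubes of a small fixed side, and let $\Pi$ be the orthogonal projection onto the span of their characteristic functions. Its rank is $N\le l^{d+1}$. By \eqref{sumgood} and the Poincar\'e inequality,
\be\label{poinc}
\|\psi\|\le2\|\Pi\psi\|+C\Gamma\|(H-E)\psi\| .
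\ee

For at least one of the values $\lambda=k\Gamma^{-2}$, $k=1,\dots,N+1$, we have
\be\label{NR}
\|\psi\|\le\Gamma^3\|(H+\lambda\Pi-E)\psi\|\qquad\text{for all $\psi$ vanishing on }\Omega_{0.9R}.
\ee
Otherwise take a normalized counterexample $\psi_k$ for each $k$. By \eqref{poinc} $\|\Pi\psi_k\|\ge\frac13$, and by self-adjointness $|\langle\Pi\psi_k,\Pi\psi_i\rangle|\le2/\Gamma$ for $i\ne k$. So the $N+1$ vectors $\Pi\psi_k$ would be linearly independent. We regard $\lambda$ as fixed as well.

For $X\subset[R,2R]$, let $\cG(X)$ be the event that
\begin{itemize}
\item \eqref{NR} holds,
\item all cubes $\Lambda_l(x)$ centered more than $3l$ away from the $x_i$ are good, and
\item those with $r(x)\in[R,2R]\setminus X$ are robust.
\end{itemize}
The set $X$ records the radii at which the configuration may already have been modified. Put $\cG=\cG([R,2R])$. On this event
\[
\widetilde G:=(H+\lambda\Pi-E)^{-1}\quad\text{satisfies}\quad\|\widetilde G\|\le\Gamma^5 .
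\]
To see this, apply \eqref{NR} to $\chi\psi$, where the cutoff $\chi$ drops from one to zero between $r(x)=0.6R$ and $0.7R$. The commutator term and $(1-\chi)\psi$ are bounded by \eqref{sumgood} with $Y=\Omega_{R/2}$.

On the real space $\operatorname{Ran}\Pi$ we define $\Psi=\widetilde G\Pi$ and the symmetric matrix $F=\lambda^{-1}-\Pi\widetilde G\Pi$. Then
\be\label{schur}
(H-E)\Psi v=\lambda Fv=v-\lambda\Pi\Psi v .
\ee
So $\Psi v$ is a solution outside $\mathcal C$, and by \eqref{sumgood}
\be\label{decay}
\|\Psi v\|_{\Omega_{r+l}}\le C\e\|\Psi v\|_{\Omega_r},\qquad r\ge R/2 .
\ee
For $r\in[R,2R]$ we introduce the Euclidean norm
\[
|v|_r^2=\|\Psi v\|^2_{\Omega_r}+\exp(-R^{3/2}-r)\|v\|^2
\]
and its dual norm $|\cdot|_r^*$. Let $s_1(r)\le\dots\le s_N(r)$ be the moduli of the eigenvalues of the form $\langle v,Fv\rangle$ relative to $|v|_r^2$. They are the min-max values of $|Fv|_r^*/|v|_r$. Hence they increase with $r$, and by \eqref{decay}
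\be\label{growth}
s_i(r+l)\ge4s_i(r).
\ee
Roughly speaking, $s_1(r)\le1$ means that an eigenvalue is closer to $E$ than the mass of its eigenfunction in $\Omega_r$. Accordingly we define
\[
\cR(r)=\cG([r,2R])\cap\{s_1(r)\le1\}.
\]

Suppose $H$ has a normalized eigenfunction $\phi$ whose eigenvalue is within $e^{-R^2}$ of $E$. Then $v=\Pi\phi$ satisfies $\|v\|\ge\frac13$ by \eqref{poinc}, and $\phi=\lambda\Psi v+O(\Gamma^5e^{-R^2})$. Applying $\Pi$ gives $\|Fv\|\le\Gamma^7e^{-R^2}$. Therefore
\be\label{incl}
\cG(\emptyset)\cap\{\dist(E,\sigma(H))\le e^{-R^2}\}\subset\cR(2R).
\ee

Finally, let $S,S'\in\cG$ be such that $W=V_{S'}-V_S$ is supported in $\Omega_{r+l}$, and mark the quantities belonging to $S'$ with a prime. Then
\be\label{change}
\Psi'-\Psi=-\widetilde G'W\Psi,\qquad F'-F=\Psi^*W\Psi' .
\ee
With \eqref{decay} this gives
\be\label{small}
\|(\Psi'-\Psi)v\|\le\sqrt\e\,\|\Psi v\|_{\Omega_r},\qquad |(F'-F)v|^*_r\le\sqrt\e\,|v|_r .
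\ee

\subsection{The switching argument}

We will modify the configuration near a place where the wave $\Psi v$ is large. There are at least of the order of $R^{d-1}$ candidates for this place, and we cannot afford a union bound over them. The next lemma avoids it, by using that the wave is still large there after the modification.

Fix $r\in[R,2R-10l]$. We call a unit cell $Z$ \emph{heavy} for $v$ if
\[
\|\Psi v\|^2_{Z\cap\Omega_r}\ge\tfrac12L^{-d}\|\Psi v\|^2_{\Omega_r}>0 .
\]
By \eqref{decay} a heavy cell meets $\Omega_r\setminus\Omega_{r+l}$. For each cell meeting this set, fix a site $x_Z$ within distance $6l$ of it such that $|r(x_Z)-r-5l|\le1$. Let $\cT_Z$ be the family of all sets that are admissible at some site of $\Lambda_{l/2}(x_Z)$. It has at most $l^{41d}$ members, among them $\emptyset$, $\{x_Z\}$ and $\{x_Z+e_1\}$.

\begin{lemma}\label{lem:switch}
Let $\cA,\cB\subset\cG$. Suppose that for each $S\in\cA$ there is a $v$ with $\|\Psi v\|_{\Omega_r}>0$ such that, for every cell $Z$ heavy for $v$, some $T\in\cT_Z$ satisfies $S\triangle T\in\cB$. Then $\PP(\cA)\le\frac12l^{50d}\,\PP(\cB)$.
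\end{lemma}

\begin{proof}
Let $P_S$ be the orthogonal projection onto the range of ${\bf 1}_{\Omega_r}\Psi$, and put $\pi_S(Z)=\operatorname{Tr}{\bf 1}_ZP_S$. Then $\sum_Z\pi_S(Z)\le N$. For $S,v,Z,T$ as in the statement, \eqref{small} and $\e\ll L^{-d}$ give
\[
\pi_{S\triangle T}(Z)\ge\frac{\|\Psi'v\|^2_{Z\cap\Omega_r}}{\|\Psi'v\|^2_{\Omega_r}}\ge\frac14\,\frac{\|\Psi v\|^2_{Z\cap\Omega_r}}{\|\Psi v\|^2_{\Omega_r}} .
\]
The heavy cells carry at least half of $\|\Psi v\|^2_{\Omega_r}$. Hence
\[
{\bf 1}_\cA(S)\le8\sum_Z\sum_{T\in\cT_Z}{\bf 1}_\cB(S\triangle T)\,\pi_{S\triangle T}(Z).
\]
Take the expectation and substitute $S\mapsto S\triangle T$ in each term. This gives $\PP(\cA)\le8l^{41d+1}N\,\PP(\cB)$.
\end{proof}

Fix an integer $J\ge40(\xi+dm+3)$, independently of $L$.

\begin{proposition}\label{prop:gain}
If $R\le r_-<r_+\le2R$ and $r_+-r_-=R/J$, then
\[
\PP(\cR(r_+))\le R^{-1/4}\,\PP(\cR(r_-)).
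\]
\end{proposition}

\begin{proof}
Put $b=100dl$ and $\sigma=R^{0.6}$. Let $\mathcal X$ be the set of multiples of $b$ in $[r_-+\sqrt R,\,r_+-\sqrt R]$. We call $r_*\in\mathcal X$ \emph{marked} if some $s_i(r_*)$ lies in $[e^{-2\sigma},e^{2\sigma}]$. By \eqref{growth}, a configuration has at most $5N\sigma$ marked radii, which is far fewer than $|\mathcal X|$. We will show that, for most $r_*$, a resonant configuration can be changed at little cost into one for which $r_*$ is marked.

Let $n_0=R^{0.45}$ and $n_{k+1}=n_k^{3/4}$, and let $k_0\le4\log\alpha$ be the first index with $n_{k_0}\le l^5$. Let $r_*\in\mathcal X$ and $r_*\le r\le r_*+R^{1/4}$. We define $\cA_k(r_*,r)$ to be the event that $\cG([r_*,r]\cup[r_+,2R])$ holds and that, for some $v\ne0$ and $\psi=\Psi v$,
\begin{align}
|Fv|^*_{r_*}&\le2^k|v|_{r_*},\label{Aa}\\
\|\psi\|_{\Omega_r}&\ge e^{-(k+1)\sqrt R}\,|v|_{r_*},\label{Ab}\\
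\|\psi\|_{\Omega_{r-b}}&\le e^{n_k}\|\psi\|_{\Omega_r}.\label{Ac}
\end{align}

\step{1} \emph{On $\cR(r_+)$, the event $\cA_0(r_*,r_*)$ holds for at least half of the $r_*\in\mathcal X$.}

Take $v\ne0$ with $|Fv|^*_{r_+}\le|v|_{r_+}$. Then \eqref{Aa} holds by monotonicity. By \eqref{decay} we have $|\cdot|_{r_+}\le\|\cdot\|$, so $\|Fv\|\le|v|_{r_+}$. Apply Theorem~\ref{thm:BK} with $\rho=CR$, starting from a unit ball on which $\psi$ has the largest norm and ending in $\Omega_{2R}$. In view of \eqref{schur} we find
\[
\|\psi\|+\|v\|\le\exp(R^{1.4})\,|v|_{r_+}.
\]
So the second term in the definition of $|v|_r$ is negligible, and $\|\psi\|_{\Omega_r}\ge\frac12|v|_r$ for $R\le r\le r_+$. This gives \eqref{Ab}. It also shows that \eqref{Ac} fails for at most $2R^{1.4}/n_0=2R^{0.95}$ radii $r=r_*$, whereas $|\mathcal X|\ge R/(2Jb)\ge R^{0.98}$.

\medskip
Before the next two steps we make two observations about a configuration in $\cA_k(r_*,r)$ and a heavy cell $Z$. First, a set $T\in\cT_Z$ affects only cubes with $r+3l\le r(x)\le r+7l$, and these are robust. Hence
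\be\label{stay}
S\triangle T\in\cG([r_*,r+b]\cup[r_+,2R]),
\ee
and \eqref{small} holds both at $r$ and at $r_*$. Second, \eqref{Ac} and Theorem~\ref{thm:BK} give
\be\label{amp}
|\psi|_{B(z,1)}\ge\exp\big(-C(n_k+l^2)\log l\big)\|\psi\|_{\Omega_r},\qquad z\in\Lambda_{l/2}(x_Z),
\ee
while $|\psi|\le C\|\psi\|_{\Omega_r}$ on $\Omega_{r+l}$.

\step{2} \emph{For $k<k_0$ we have $\PP(\cA_k(r_*,r))\le l^{50d}\max_{r'}\PP(\cA_{k+1}(r_*,r'))$, where $r'=r+ib$ with integers $1\le i\le\sqrt{n_k}/b$.}

Write $n=n_k>l^5$. We apply Theorem~\ref{thm:far}, centered at $x_Z$, with a point $y$ lying a distance $\sqrt n$ further out. By \eqref{amp} and \eqref{small}, its hypothesis holds with exponent $Cn\log n$. So for one of $T=\emptyset,\{x_Z\},\{x_Z+e_1\}$ the new wave $\psi'=\Psi'v$ satisfies
\[
\|\psi'\|_{\Omega_{r+\sqrt n}}\ge\exp\big(-n(\log n)^C\big)\|\psi\|_{\Omega_r},\qquad \|\psi'\|_{\Omega_r}\le2\|\psi\|_{\Omega_r}.
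\]
Thus, for at least half of the $r'$,
\[
\log\frac{\|\psi'\|_{\Omega_{r'-b}}}{\|\psi'\|_{\Omega_{r'}}}\le Cb\sqrt n\,(\log n)^C\le n^{3/4}.
\]
The new configuration also satisfies \eqref{Aa} and \eqref{Ab} for $k+1$ and $r'$, by \eqref{small} and $n(\log n)^C\le\frac12\sqrt R$. By \eqref{stay}, it therefore lies in the event $\cB$ that $\cA_{k+1}(r_*,r')$ holds for at least half of the $r'$. Now use Lemma~\ref{lem:switch} and Markov's inequality. Since $\sum_{k<k_0}\sqrt{n_k}\le R^{1/4}$, the radii stay in the permitted range when this step is iterated from $r=r_*$.

\step{3} \emph{We have $\PP(\cA_{k_0}(r_*,r))\le l^{50d}\,\PP(\cR(r_-)\cap\{r_*\text{ is marked}\})$.}

The cube $\Lambda_l(x_Z)$ is robust, so $\Lambda_{l/2}(x_Z)$ contains a nice site $z$. For $T$ admissible at $z$, let $\psi_T$ be the wave $\Psi v$ of the configuration $S\triangle T$. By \eqref{change} and \eqref{amp}, Lemma~\ref{lem:nice} applies to this family. By \eqref{change} again, the pairing in that lemma is the difference of the values of $\langle v,Fv\rangle$ for two such configurations. Using \eqref{amp} and \eqref{Ab}, we see that one of the two satisfies
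\[
|\langle v,F'v\rangle|\ge e^{-\sigma}|v|^2_{r_*},\qquad |F'v|^*_{r_*}\le2^{k_0+1}|v|_{r_*},
\]
where the norms are those of the new configuration. If $r_*$ were not marked for it, we could split $v$ into the parts with small and with large eigenvalues and obtain
\[
|\langle v,F'v\rangle|\le e^{-2\sigma}\big(|v|_{r_*}^2+(|F'v|^*_{r_*})^2\big)<e^{-\sigma}|v|_{r_*}^2 .
\]
So $r_*$ is marked. Moreover $s_1(r_*)\le2^{k_0+1}$, hence $s_1(r_-)\le1$ by \eqref{growth}. By \eqref{stay} the new configuration lies in $\cR(r_-)$, and Lemma~\ref{lem:switch} applies.

\step{4} We combine the three steps and sum over $r_*$:
\[
\frac{R}{4Jb}\,\PP(\cR(r_+))\le\sum_{r_*\in\mathcal X}\PP(\cA_0(r_*,r_*))\le l^{50d(k_0+1)}\cdot5N\sigma\,\PP(\cR(r_-)).
\]
By \eqref{alpha}, $20JbNl^{50d(k_0+1)}\le l^{\alpha/100}\le R^{1/10}$. As $\sigma=R^{0.6}$, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:wegner}.}
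It suffices to treat $\xi\ge4d\alpha$. Applying Proposition~\ref{prop:gain} $J$ times gives $\PP(\cR(2R))\le R^{-J/4}\le L^{-\xi-dm-3}$. We sum over the at most $L^{dm+1}$ choices of $x_1,\dots,x_m$ and $\lambda$. With \eqref{fewbad}, \eqref{incl} and $R^2\le L^{2/9}$ this yields
\be\label{weg}
\PP\big\{\dist(E,\sigma(H_S^L))\le\exp(-L^{2/9})\big\}\le L^{-\xi-1}.
\ee

To continue the induction we show $G(\rho)$ for $L/3\le\rho\le L/2$. Embed $\Lambda_\rho(0)$ in the torus and discard the events in \eqref{fewbad} and \eqref{weg}. The set $\Lambda_\rho(0)\setminus\Lambda_{\rho/2}(0)$ contains a cubical shell of width $cL$ which avoids $\mathcal C$. Let $\psi\in H^2(\Lambda_\rho(0))$ and $f=(H-E)\psi$. By iterating \eqref{sumgood}, the norm of $\psi$ on the middle third of this shell is at most $e^{-cL/l}\|\psi\|+C\Gamma\|f\|$. Let $\chi$ be a cutoff which drops from one to zero inside this middle third. Then
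\[
\|\psi\|_{\Lambda_{\rho/2}(0)}\le\exp(L^{2/9})\,\|(H-E)\chi\psi\|\le C\exp(L^{2/9})\big(e^{-cL/l}\|\psi\|+\Gamma\|f\|\big).
\]
So $\Lambda_\rho(0)$ is good. Starting from \eqref{initial}, we conclude that $G(\rho)$ holds for all $\rho\ge l_0$, and hence \eqref{weg} holds for all $L\ge l_0^\alpha$.
\qed

\subsection{Multi-scale Analysis: Proof of Theorem \ref{thm:loc}}

With the Wegner estimate at hand, the standard multi-scale analysis applies. As the local Hamiltonian of a cube $\Lambda_L(x)$ we take the torus operator built from the sites of that cube. These operators are independent for disjoint cubes and obey the Weyl bound. They agree with $H_S$ at distance $r_0$ from the boundary. So the geometric resolvent inequality and the eigenfunction decay inequality hold if $\chi^{\rm out}$ denotes the characteristic function of the boundary layer of width $r_0+2$; the width affects only constants. Let $\chi^{\rm int}$ be the characteristic function of $\Lambda_{L/3}(x)$.

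We use the following consequence of \cite[Chapter 3]{S} and \cite[Corollaries 2.2 and 3.2]{DS}, with the parameters $\Theta=\frac14$ and $\beta=\frac35$. Let $\xi>4s+d$, and suppose the estimate of Theorem~\ref{thm:wegner} holds on an open interval $I_0$ for all large $L$. Then there is an $\bar L$ with the following property. Suppose that for one odd multiple $L\ge\bar L$ of three, and an open interval $I_1$ with closure in $I_0$,
\be\label{ils}
\PP\big\{\forall E\in I_1:\ \|\chi^{\rm out}(H_S^L-E)^{-1}\chi^{\rm int}\|\le\exp(-L^{3/5})\big\}\ge1-L^{-2\xi}.
\ee
Then almost surely the spectrum in $I_1$ is pure point with exponentially decaying eigenfunctions, and \eqref{dyn} holds for compact intervals $I\subset I_1$.

It remains to check \eqref{ils}. For large $L$, with probability at least $1-L^{-2\xi}$, every point of the torus is within distance $w_L$ of a copy. Then $H^L_S\ge E_0+2L^{-1/4}$ by Lemma~\ref{lem:lift}. The Combes--Thomas estimate now gives \eqref{ils} with $I_1=(E_0-L^{-1/4},E_0+L^{-1/4})$. This interval lies in the one provided by Theorem~\ref{thm:wegner} once $L$ is large.
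\qed

\appendix

\section{Unique continuation estimates}

In this appendix $W$ is real and bounded, and the constants depend on $\|W\|_\infty$. Let $D$ be open and connected, $B\subset D$ a ball and $Y\subset D$ compact. The three-ball inequality implies that solutions of $-\Delta\psi+W\psi=0$ in $D$ satisfy
\be\label{PS}
|\psi|_Y\le C\|\psi\|_B^\gamma\,|\psi|_D^{1-\gamma},
\ee
where $C$ and $\gamma\in(0,1)$ also depend on the three sets.

At large distances we use the estimate of Bourgain and Kenig \cite[Lemma 3.10]{BK}, in the explicit form given in \cite[Section 3]{BKl}.

\begin{theorem}\label{thm:BK}
Let $\rho\ge5$, $|x-y|\le\rho$, and let $\psi\in H^2(B(x,10\rho))$ be real with $-\Delta\psi+W\psi=\zeta$. If $\|\psi\|_{B(x,10\rho)}\le e^n\|\psi\|_{B(x,1)}$, then
\[
\|\psi\|_{B(y,1)}+\|\zeta\|_{B(x,10\rho)}\ge\exp\big(-C(\rho^{4/3}+n)\log\rho\big)\,\|\psi\|_{B(x,1)} .
\]
\end{theorem}

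Finally we need a classical Carleman estimate. For $f\in H^2$ with compact support in $\R^d\setminus\{0\}$ and $\tau\in\frac14+\N$,
\be\label{carl}
\big\||x|^\tau f\big\|\le\frac4\tau\,\big\||x|^{\tau+2}\Delta f\big\| .
\ee
Indeed, write $f=r^{-\tau-d/2}\tilde f(t)Y$ with $t=\log r$ and a spherical harmonic $Y$ of degree $k$. Then $r^2\Delta$ acts on $\tilde f$ as
\[
\big(\partial_t-\tau-\tfrac d2-k\big)\big(\partial_t-\tau+\tfrac d2-2+k\big).
\]
After Fourier transformation in $t$, the two factors have modulus at least $\tau$ and $\frac14$, respectively.

\begin{thebibliography}{99}

\bibitem{BK} J. Bourgain, C. Kenig: On localization in the continuous Anderson--Bernoulli model in higher dimension. Invent. Math. {\bf 161} (2005), 389--426.

\bibitem{BKl} J. Bourgain, A. Klein: Bounds on the density of states for Schr\"odinger operators. Invent. Math. {\bf 194} (2013), 41--72.

\bibitem{CL} L. Caffarelli, W. Littman: Representation formulas for solutions to $\Delta u-u=0$ in $\R^n$. In: Studies in Partial Differential Equations, MAA Stud. Math. {\bf 23} (1982), 249--263.

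\bibitem{CPS} D. Colton, L. P\"aiv\"arinta, J. Sylvester: The interior transmission problem. Inverse Probl. Imaging {\bf 1} (2007), 13--28.

\bibitem{DSS} D. Damanik, R. Sims, G. Stolz: Localization for one-dimensional, continuum, Bernoulli--Anderson models. Duke Math. J. {\bf 114} (2002), 59--100.

\bibitem{DS} D. Damanik, P. Stollmann: Multi-scale analysis implies strong dynamical localization. Geom. Funct. Anal. {\bf 11} (2001), 11--29.

\bibitem{DiS} J. Ding, C. Smart: Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice. Invent. Math. {\bf 219} (2020), 467--506.

\bibitem{ETV} A. Elgart, M. Tautenhahn, I. Veseli\'c: Anderson localization for a class of models with a sign-indefinite single-site potential via fractional moment method. Ann. Henri Poincar\'e {\bf 12} (2011), 1571--1599.

\bibitem{GK} F. Germinet, A. Klein: A comprehensive proof of localization for continuous Anderson models with singular random potentials. J. Eur. Math. Soc. {\bf 15} (2013), 53--143.

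\bibitem{HK} P. Hislop, F. Klopp: The integrated density of states for some random operators with nonsign definite potentials. J. Funct. Anal. {\bf 195} (2002), 12--47.

\bibitem{I} J. Imbrie: Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder. Rev. Math. Phys. {\bf 33} (2021), 2150024.

\bibitem{K} F. Klopp: Localization for some continuous random Schr\"odinger operators. Comm. Math. Phys. {\bf 167} (1995), 553--569.

\bibitem{KN} F. Klopp, S. Nakamura: Spectral extrema and Lifshitz tails for non-monotonous alloy type models. Comm. Math. Phys. {\bf 287} (2009), 1133--1143.

\bibitem{LLZ} L. Li, S. Liu, L. Zhang: Localization near the edge for the lattice Anderson--Bernoulli model in general dimension. Preprint, arXiv:2609.30209.

\bibitem{LZ} L. Li, L. Zhang: Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle. Duke Math. J. {\bf 171} (2022), 327--415.

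\bibitem{S} P. Stollmann: Caught by Disorder: Bound States in Random Media. Birkh\"auser, Boston, 2001.

\bibitem{V} I. Veseli\'c: Wegner estimate and the density of states of some indefinite alloy-type Schr\"odinger operators. Lett. Math. Phys. {\bf 59} (2002), 199--214.

\end{thebibliography}

\end{document}
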